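\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
{\theoremstyle{definition}\newtheorem{example}[theorem]{Example}}

\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\M}{\operatorname{M}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Ufin}{\mathcal{U}_{\text{\rm fin}}}
\newcommand{\actson}{\curvearrowright}
\newcommand{\al}{\alpha}
\newcommand{\si}{\sigma}
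\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\hx}{\hat{x}}

\begin{document}
\begin{center}
{\LARGE\bf The optimal range of superrigidity for linear\vspace{0.5ex}\\ and projective actions of lattices in $\SL(n,\R)$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We show that the linear action on $\R^n$ of any lattice in $\SL(n,\R)$ is $\Ufin$-cocycle superrigid for all $n \geq 3$. This answers a question of Popa and Vaes, who treated $n \geq 5$. The action on $n \times k$ matrices is $\Ufin$-cocycle superrigid if and only if $k \neq n-1$, and orbit equivalence superrigidity holds on every flag manifold except the manifold of full flags. These results follow from an extension theorem: for any trace preserving action of $\SL(n,\R)$, every unitary $1$-cocycle of the subgroup $\SL(2,\R) \ltimes \R^2$ extends uniquely to $\SL(n,\R)$.
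\end{abstract}

\section{Introduction and statement of main results}

A Polish group is \emph{of finite type} when it embeds as a closed subgroup in the unitary group of a II$_1$ factor with separable predual. Countable groups and compact metrizable groups are examples. Following \cite{Po,PV}, a non-singular action of a locally compact second countable group is called \emph{$\Ufin$-cocycle superrigid} if each measurable $1$-cocycle with values in a Polish group of finite type is cohomologous to a continuous group morphism.

Let $\Gamma < \SL(n,\R)$ be a lattice. Popa and Vaes \cite[Theorem 1.3]{PV} established this property for $\Gamma \actson \R^n$ when $n \geq 5$, and for the action on the space $\M_{n,k}(\R)$ of $n \times k$ matrices when $n \geq 4k+1$. They deduced orbit equivalence (OE) superrigidity for the flag manifolds of signature $(d_1,\ldots,d_l,n)$ with $n \geq 4d_l+1$. These bounds come from their method, which needs property (T) for the diagonal action on $X^2$ and ergodicity of the diagonal action on $X^4$. The cases $\R^3$ and $\R^4$ were left open in \cite[Section 5.1]{PV}. The later superrigidity theorems of \cite{Io,DV,VV} reach $n=3$, but they concern dense subgroups and countable targets. We know of no subsequent improvement for lattices. Our first theorem determines the exact range.

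\begin{theorem}\label{thm.linear}
Let $n \geq 2$ and let $\Gamma < \SL(n,\R)$ be a lattice.
\begin{enumerate}
\item For $k \geq 1$, the action $\Gamma \actson \M_{n,k}(\R)$ is $\Ufin$-cocycle superrigid if and only if $k \neq n-1$. In particular, $\Gamma \actson \R^n$ is $\Ufin$-cocycle superrigid if and only if $n \geq 3$.
\item If $n \geq k+2$ and $\Delta < \GL(k,\R)$ is any closed subgroup, the left-right action $\Gamma \times \Delta \actson \M_{n,k}(\R)$ is $\Ufin$-cocycle superrigid. So is the action of the quotient of $\Gamma \times \Delta$ by the subgroup that acts trivially.
\item If $n \geq 3$ and $\Gamma$ has finite index in $\SL(n,\Z)$, the affine action $\Gamma \ltimes \Z^n \actson \R^n$ is $\Ufin$-cocycle superrigid.
\end{enumerate}
\end{theorem}

Note that $\Gamma \actson \R^3$ does not have property (T), by \cite[Lemma 5.6]{PV}.

From now on, $G = \SL(n,\R)$ with $n \geq 3$. We write $x_{ij}(t)$ for the elementary matrices, $L$ for the upper left copy of $\SL(2,\R)$ in $G$, and
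$$T = \{x_{13}(s)x_{23}(t) \mid s,t \in \R\} \; , \qquad H = L \ltimes T \cong \SL(2,\R) \ltimes \R^2 \; .$$
Call a closed subgroup $S < G$ \emph{admissible} if it contains a conjugate of $H$ or of its transpose. Every non-minimal parabolic subgroup is admissible. So are the pointwise stabilizer of $k \leq n-2$ vectors and the standard copies of $\SL(m,\R)$, $m \geq 3$.

\begin{theorem}\label{thm.general}
For every lattice $\Gamma < G$ and every admissible subgroup $S < G$, the action $\Gamma \times S \actson G$ given by $(\gamma,s) \cdot x = \gamma x s^{-1}$ is $\Ufin$-cocycle superrigid.
\end{theorem}

We next describe all actions that are stably orbit equivalent (SOE) with $\Gamma \actson G/S$. For this notion and for induced actions, see \cite[Definition 1.4]{PV}.

\begin{theorem}\label{thm.OE}
Let $\Gamma < G$ be a lattice and $S \neq G$ an admissible subgroup. Put $Z = \Gamma \cap \{\pm 1\}$ and $Z_0 = Z \cap S$. The action $\Gamma/Z_0 \actson G/S$ is essentially free and ergodic. An essentially free, ergodic, non-singular action of a countable group is SOE with it if and only if it is conjugate to an induction of
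$$(\Gamma \times S)/N \actson G/N$$
for some open normal subgroup $N \lhd \Gamma \times S$ with $\{(z,z) \mid z \in Z_0\} \subset N \subset Z \times S$.
\end{theorem}

\begin{example}
For $G/S = \R^n \setminus \{0\}$, $n \geq 3$, the list consists of $\Gamma \actson \R^n$ and, when $-1 \in \Gamma$, its quotient by $\{\pm 1\}$. If $S$ is a proper non-minimal parabolic subgroup, the list is finite and consists of actions on finite covers of the flag manifold $G/S$. This applies to $\SL(3,\Z)$ acting on the projective plane, and to all Grassmannians with $n \geq 3$. The one remaining flag manifold, that of full flags, has to be excluded: the action on it is amenable, hence orbit equivalent with an action of $\Z$ by \cite{CFW}.
\end{example}

These theorems rest on the following statement, which involves no lattice and assumes no ergodicity. If $\al$ is an action on a von Neumann algebra $M$, a \emph{$1$-cocycle} is a strongly continuous map $c$ into $\cU(M)$ such that $c(gh) = c(g)\al_g(c(h))$.

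\begin{theorem}\label{thm.extension}
Let $\al$ be a continuous trace preserving action of $G$ on a tracial von Neumann algebra $(M,\tau)$ with separable predual. Every $1$-cocycle $c : H \to \cU(M)$ has a unique extension to a $1$-cocycle $G \to \cU(M)$. If $c$ takes values in a closed, globally $\al$-invariant subgroup of $\cU(M)$, then so does the extension.
\end{theorem}

The proof has four steps. We first show that, for the action twisted by $c$, every $T$-fixed element of $M$ is $H$-fixed. This is the main difficulty, and it is where we compensate for the lack of property (T). The argument combines a shearing computation, as in Ratner's work \cite{Ra}, with a Hilbert space form of the Blakley--Roy inequality \cite{BR}. Secondly, we extend $c$ to a diagonal matrix commuting with $L$. Here we play relative property (T) against a deformation, in the manner of \cite{Po} and of the local rigidity results surveyed in \cite{Fu}. Thirdly, we construct stable and unstable holonomies for that matrix. Their convergence comes from a regularity lemma modeled on Burger's proof of relative property (T) \cite{Bu}. Finally, we verify the Steinberg relations. The use of holonomies together with these relations is due to Damjanovi\'c and Katok \cite{DK} in the setting of H\"older cocycles; see also \cite{Vi}. Our cocycles are only measurable.

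\section{Preliminaries}

In Sections 2 to 4, we fix $G \actson^{\al} (M,\tau)$ as in Theorem \ref{thm.extension}. We denote by $(M)_1$ the unit ball of $M$. Trace preserving automorphisms are also viewed as unitaries on $L^2(M)$.

Form the crossed product of $M$ by the discrete group underlying $G$, with its trace and its canonical unitaries $u_g$. The set $\cE = \{v u_g \mid v \in \cU(M), g \in G\}$ is a Polish group for the topology of $\cU(M) \times G$. A \emph{lift} of a closed subgroup $S < G$ is a continuous morphism $S \to \cE$ of the form $s \mapsto \hat s = c(s)u_s$. Thus lifts and $1$-cocycles are the same thing. A lift defines an action $\si_s = \Ad \hat s$ of $S$ on $M$.

We use the following standard facts.
\begin{itemize}
\item[(F1)] In a unitary representation of $\SL(m,\R)$, $m \geq 2$, a vector fixed by an unbounded subgroup is invariant (Howe--Moore, see \cite[Chapter 2]{Zi}).
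\item[(F2)] The pair $(H,T)$ has relative property (T), see \cite[Section 1.4]{BHV}. So, uniformly over all unitary representations of $H$, a unit vector that is sufficiently invariant under a large compact set is close to a $T$-invariant vector.
\item[(F3)] In a unitary representation, the projection of a vector onto the invariant vectors belongs to the closed convex hull of its orbit.
\item[(F4)] A continuous morphism $\rho$ from $\SL(2,\R)$ to the unitary group of a tracial von Neumann algebra is trivial. Indeed, $\|\rho(x_{ij}(t))-1\|_2$ does not change when $t$ is multiplied by a positive number, so it vanishes.
\end{itemize}

Given a lift of $L$, put $d = \diag(2,1/2,1,\ldots,1) \in L$ and define the subgroups
$$\cE_+ = \{x \in \cE \mid \hat d^{-m} x \hat d^{m} \to 1\} \; , \qquad \cE_- = \{x \in \cE \mid \hat d^{m} x \hat d^{-m} \to 1\} \; ,$$
where $m \to +\infty$.

\begin{lemma}\label{lem.contract}
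If $x \in \cE_+ \cap \cU(M)u_g$, then $x = \lim_m \hat d^{m} \, u_{d^{-m}gd^m} \, \hat d^{-m}$, and symmetrically for $\cE_-$. In particular, the projection $\cE \to G$ is injective on $\cE_+$ and on $\cE_-$.
\end{lemma}
\begin{proof}
We have $\|\hat d^{-m} x \hat d^m - u_{d^{-m}gd^m}\|_2 \to 0$, and conjugation by $\hat d^m$ preserves $\|\cdot\|_2$.
\end{proof}

For $i \geq 3$, consider the column and row groups
$$C_i = \{x_{1i}(s)x_{2i}(t) \mid s,t \in \R\} \; , \qquad R_i = \{x_{i1}(s)x_{i2}(t) \mid s,t \in \R\} \; .$$
Each is a copy of $\R^2$ normalized by $L$, and $C_3 = T$. For a subgroup $V < G$, call $\cF \subset (M)_1$ \emph{$V$-equicontinuous} if $\sup_{\xi \in \cF}\|\al_v(\xi)-\xi\|_2 \to 0$ as $v \to e$ in $V$.

\begin{lemma}\label{lem.regular}
Let $V$ be one of the groups $C_i$, $R_i$ and let $\cF \subset (M)_1$. Assume that for every $l \in L$, there is a $V$-equicontinuous set $\cA_l \subset (M)_1$ such that $\al_l(\xi) \in \cA_l \, \xi \, \cA_l$ for all $\xi \in \cF$. Then $\cF$ is $V$-equicontinuous.
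\end{lemma}
\begin{proof}
Let $\mathsf P$ be the spectral measure of $\al|_V$ on $\widehat V = \R^2$. We have $\al_l \mathsf P(\Omega) \al_l^{-1} = \mathsf P(l \cdot \Omega)$, where $L$ acts on $\widehat V$ as the full group $\SL(2,\R)$. For $r > 0$, cover $\Omega = \{|\chi| \geq r\}$ by
$$\Omega_1 = \Omega \cap \{|\chi_1| \geq |\chi_2|\} \quad\text{and}\quad \Omega_2 = \Omega \cap \{|\chi_2| \geq |\chi_1|\} \; .$$
There are $l_{ij} \in L$, $i \in \{1,2\}$, $1 \leq j \leq 8$, independent of $r$, with the following property: for fixed $i$, the closed $r/5$-neighborhoods $\Omega_{ij}$ of the sets $l_{ij} \cdot \Omega_i$ are disjoint subsets of $\Omega$. For $i=1$, take $\diag(4,1/4)$ followed by the rotation over $j\pi/8$. The case $i=2$ is symmetric.

Fix $\eps > 0$ and put $\cA = \bigcup_{i,j} \cA_{l_{ij}}$. For $r$ large, there is a probability density $\phi$ on $V$ whose Fourier transform is supported in the ball of radius $r/10$ and such that $a^0 = \int \phi(v)\al_v(a) \, dv$ satisfies $\|a^0-a\|_2 \leq \eps$ for all $a \in \cA$. Left or right multiplication by $a^0$, or by its adjoint, moves spectral supports by at most $r/10$. If $\xi \in \cF$ and $\al_{l_{ij}}(\xi) = a_1 \xi a_2$ with $a_1,a_2 \in \cA$, we therefore get
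$$\|\mathsf P(\Omega_i)\xi\|_2 \leq \|\mathsf P(l_{ij} \cdot \Omega_i)(a_1^0 \xi a_2^0)\|_2 + 2\eps \leq \|\mathsf P(\Omega_{ij})\xi\|_2 + 2\eps \; .$$
Put $t = \|\mathsf P(\Omega)\xi\|_2$. For each $i$, some $j$ satisfies $\|\mathsf P(\Omega_{ij})\xi\|_2 \leq t/\sqrt 8$. So $t \leq \sqrt 2 \, (t/\sqrt 8 + 2\eps)$, whence $t \leq 6\eps$. It follows that $\|\al_v(\xi)-\xi\|_2 \leq r|v| + 12\eps$ for all $\xi \in \cF$ and $v \in V$.
\end{proof}

\section{The $T$-fixed elements are $H$-fixed}

\begin{theorem}\label{thm.fixed}
Let $c : H \to \cU(M)$ be a $1$-cocycle and $\si_h = \Ad c(h) \circ \al_h$. Every element of $M$ that is fixed by $\si(T)$ is fixed by $\si(H)$.
\end{theorem}

Let $B \subset M$ be the fixed point algebra of $\si(T)$. Since $T$ is normal, $\si$ defines an action of $L$ on $B$. Assuming that this action is non-trivial, we construct random elements $b_m \in B$ that oscillate rapidly along $x_{12}$. Because they are $T$-fixed, a commutator relation prevents them from correlating with elements that vary slowly along $x_{32}$. On the other hand, smoothing the cocycle one step at a time produces such slowly varying elements, and a positivity argument shows that they do correlate with $b_m$.

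For $z \in \R^2 \setminus \{0\}$, define the one-parameter group $h_z(s) \in L$ by $h_z(s)z' = z' + s \det(z,z')z$. Then $h_{e_1}(s) = x_{12}(s)$, $l h_z(s) l^{-1} = h_{lz}(s)$ and $h_{tz}(s) = h_z(t^2s)$. Let $A_z$ be the self-adjoint generator of $s \mapsto \si_{h_z(s)}$ on $L^2(B)$. With $d\nu(s) = \frac12 e^{-|s|}ds$, put
$$F_z = (1+A_z^2)^{-1} = \int_\R \si_{h_z(s)} \, d\nu(s) \quad\text{and}\quad |\xi|_z^2 = \langle F_z^\theta \xi,\xi\rangle \; .$$
The exponent $\theta \in (0,1/4]$ will be chosen later. Observe that $|\si_l(\xi)|_z = |\xi|_{l^{-1}z}$ and $A_{tz} = t^2A_z$.

\subsection{An upper bound for correlations}

\begin{lemma}\label{lem.shear}
Let $f$ be a smooth, compactly supported probability density for the left Haar measure of $H$, and put $y = \int f(h)c(h) \, dh$. There is a constant $C$ with the following property. If $b \in (B)_1$ and if $\zeta \in (M)_1$ satisfies $\|\al_{x_{32}(t)}(\zeta)-\zeta\|_2 \leq R|t|$ for all $t \in \R$, then for all $\delta,\rho \in (0,1]$,
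$$|\langle y^*by,\zeta\rangle| \leq \bigl(2(\delta\rho)^{-\theta}\,|b|_{e_1} + C\delta\bigr)^{1/2} + R\rho \; .$$
\end{lemma}
\begin{proof}
The cocycle identity gives $c(h)\al_h(y) = \int f(h^{-1}h')c(h') \, dh'$. So $\|c(h)\al_h(y)-y\| = O(|s|)$ for $h = x_{12}(s)$ and for $h = x_{13}(s)$. Writing $\tilde b = y^*by$, we obtain
$$\|\al_{x_{13}(s)}(\tilde b)-\tilde b\| = O(|s|) \; , \qquad \|\al_{x_{12}(s)}(\tilde b)-y^*\si_{x_{12}(s)}(b)y\| = O(|s|) \; ,$$
uniformly in $b \in (B)_1$ and $s \in \R$. Since $x_{13}(s)x_{32}(t) = x_{32}(t)x_{12}(st)x_{13}(s)$, it follows for $0 < |t| \leq 1$ that
\begin{align*}
\langle \al_{x_{32}(t)}(\tilde b),\tilde b\rangle
&= \langle \al_{x_{32}(t)}\al_{x_{12}(st)}\al_{x_{13}(s)}(\tilde b),\al_{x_{13}(s)}(\tilde b)\rangle \\
&= \langle \al_{x_{32}(t)}(y^*\si_{x_{12}(st)}(b)y),\tilde b\rangle + O(|s|) \; .
\end{align*}
Replace $s$ by $\delta s$ and integrate against $\nu$. Using $(1+\delta^2t^2\lambda^2)^{-2} \leq (\delta|t|)^{-2\theta}(1+\lambda^2)^{-\theta}$, we find
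$$|\langle \al_{x_{32}(t)}(\tilde b),\tilde b\rangle| \leq \|(1+\delta^2t^2A_{e_1}^2)^{-1}b\|_2 + C\delta \leq (\delta|t|)^{-\theta}|b|_{e_1} + C\delta \; .$$
Put $\bar b = \rho^{-1}\int_0^\rho \al_{x_{32}(t)}(\tilde b) \, dt$. The mean of $|t-t'|^{-\theta}$ over $[0,\rho]^2$ is at most $2\rho^{-\theta}$. Hence $\|\bar b\|_2^2 \leq 2(\delta\rho)^{-\theta}|b|_{e_1} + C\delta$. Finally, $|\langle \tilde b - \bar b,\zeta\rangle| \leq R\rho$.
\end{proof}

\subsection{Rapidly oscillating elements of $B$}

In this subsection, we assume that $L$ acts non-trivially on $B$, and we put $\eta = 1/200$. Let $1-p$ be the largest central projection of $B$ such that $B(1-p)$ is pointwise fixed by $L$. Then $p$ is non-zero and $L$-fixed.

Call $w \in B$ \emph{Lipschitz} if $\|\si_{\exp Y}(w)-w\| = O(\|Y\|)$ for $Y$ in the Lie algebra of $L$, where the left hand side is the operator norm. Lipschitz elements form a $*$-algebra that is stable under taking inverses. Applying $\si_l$ multiplies a Lipschitz constant by at most $\|\Ad l\|$. Convolution with a smooth probability density on $L$ approximates any element of $(Bp)_1$ in $\|\cdot\|_2$ by Lipschitz elements of $(Bp)_1$. Denote by $\ell(w)$ the operator of left multiplication by $w$ on $L^2(B)$.

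\begin{lemma}\label{lem.w}
There exist unitaries $v_1,\ldots,v_r \in Bp$, Lipschitz elements $w_1,\ldots,w_r \in (Bp)_1$ and a neighborhood $\mathcal O$ of $\{\pm e_1\}$ in the unit circle such that $\|w_i-v_i\|_2 \leq 10^{-3}\|p\|_2$ for all $i$ and
$$\frac1r\sum_{i=1}^r \ell(w_i)^* F_z \, \ell(w_i) \leq \eta \quad\text{for all}\;\; z \in \mathcal O \; .$$
\end{lemma}
\begin{proof}
Write $\beta_s = \si_{x_{12}(s)}$. For $s \neq 0$, let $\xi_s$ be the projection of $1$ onto
$$I_s = \{\xi \in L^2(B) \mid w\xi = \xi\beta_s(w) \;\text{for all}\; w \in B\} \; .$$
By (F3), $\xi_s \in B$. We have $\si_l(\xi_s) = \xi_{s'}$ whenever $l x_{12}(s) l^{-1} = x_{12}(s')$. So $\xi_s$ is fixed by $x_{12}(\R)$, and hence by $L$, by (F1). It follows that $\xi_{ts} = \xi_s$ for all $t > 0$. Letting $t \to 0$ in $w\xi_s = \xi_s\beta_{ts}(w)$, we see that $\xi_s$ is central. Then $\beta_s$ fixes $B\xi_s$ pointwise, and by (F1) so does $L$. Thus $p\xi_s = 0$, which means that $p \perp I_s$.

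Let $\cU(B)$ act on $L^2(\R,\nu;L^2(B))$ by $(v \cdot \xi)(s) = v\xi(s)\beta_s(v)^*$. An invariant vector satisfies $\xi(s) \in I_s$ for a.e.\ $s$, so it is orthogonal to the constant function $p$. Fix $\eps > 0$. By (F3), there are $v_1,\ldots,v_r \in \cU(Bp)$ such that
$$\int \Bigl\| \frac1r\sum_i v_i^*\beta_s(v_i)\Bigr\|_2^2 \, d\nu(s) < \eps \; .$$
Choose Lipschitz elements $v_i' \in (Bp)_1$ with $\|v_i'-v_i\|_2 < \eps$ for which the same inequality holds. Put
$$q'(s) = \frac1r\sum_i v_i'^*\beta_s(v_i') \; , \qquad Y = \int q'(s)q'(s)^* \, d\nu(s) \; , \qquad e = (p+\eta^{-2}Y)^{-1} \in Bp \; .$$
The Lipschitz constant of $q'(s)$ grows polynomially in $s$, so $Y$ and $e$ are Lipschitz. Moreover $\|p-e\|_2^2 \leq \eta^{-2}\tau(Y) < \eta^{-2}\eps$. For $\eps$ small, the elements $w_i = v_i'e$ are therefore as close to $v_i$ as required.

Define $q_z(s) = \frac1r\sum_i w_i^*\si_{h_z(s)}(w_i)$ and $Y_z = \int q_z(s)q_z(s)^* \, d\nu(s)$. Since $q_{e_1}(s) = e \, q'(s)\beta_s(e)$, we have $Y_{\pm e_1} \leq eYe \leq \eta^2/4$. The map $z \mapsto Y_z$ is norm continuous, so $\|Y_z\| \leq \eta^2$ on a neighborhood $\mathcal O$ of $\{\pm e_1\}$. For $z \in \mathcal O$ and a unit vector $\xi \in L^2(B)$, we conclude that
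$$\frac1r\sum_i \langle F_z(w_i\xi),w_i\xi\rangle = \int \langle \si_{h_z(s)}(\xi),q_z(s)^*\xi\rangle \, d\nu(s) \leq \|Y_z\|^{1/2} \leq \eta \; . \qedhere$$
\end{proof}

For $D \geq 16$, define $\theta$ by $D^{2\theta} = 2$ and put $\iota = \bigl(\begin{smallmatrix} 0 & -D \\ 1/D & 0\end{smallmatrix}\bigr) \in L$. Equip
$$\Omega = \SO(2) \times \{1,\ldots,r\} \times \{\pm 1\} \times \{1,\ldots,r\} \times \SO(2)$$
with the product of the uniform probability measures. For $\om = (k,i,\epsilon,j,k') \in \Omega$, put
$$l(\om) = k\,\iota^{\epsilon}k' \quad\text{and}\quad g(\om) = \hat k \, w_i^* \, \hat\iota^{\,\epsilon} \, w_j \, \hat k' \in (Bp)_1 \, \widehat{l(\om)} \; .$$
Let $\om_1,\om_2,\ldots$ be independent random elements of $\Omega$. Let $\om_m'$ be obtained from $\om_m$ by keeping $k,\epsilon,k'$ and sampling $i,j$ afresh, independently of everything else. Since $l(\om_m') = l(\om_m)$, we can define
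$$b_m = g(\om_1) \cdots g(\om_m) \, \bigl(g(\om_1') \cdots g(\om_m')\bigr)^* \in (Bp)_1 \; , \qquad b_0 = p \; .$$

\begin{lemma}\label{lem.oscillate}
If $D$ is large enough, then $\E \, |b_m|_z^2 \leq 0.3^m$ for all $m$ and all unit vectors $z$.
\end{lemma}
\begin{proof}
Let $W$ be any operator on $L^2(B)$ of the form $W\xi = w\xi w'$, with $w,w'$ among the $w_i$ and $w_i^*$. It is a contraction. Since $w$ and $w'$ are Lipschitz, $W^*$ preserves the domain of $A_z$ and $\|A_zW^*\xi\|_2 \leq \|A_z\xi\|_2 + C_0\|\xi\|_2$ for all unit vectors $z$. So $F_z^{-1/2}W^*F_z^{1/2}$ is bounded. Taking adjoints gives $W^*F_zW \leq C_1F_z$, with $C_1$ independent of $z$ and $D$.

The function $t \mapsto t^\theta$ is operator monotone. Hansen's inequality \cite{Ha} says that $W^*F_z^\theta W \leq (W^*F_zW)^\theta$, so that
\begin{equation}\label{eq.one}
W^*F_z^\theta W \leq C_1^\theta F_z^\theta \; .
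\end{equation}
Now let $W\xi = w_j\xi w_{j'}^*$ with $j,j'$ independent and uniform, and let $z \in \mathcal O$. The positive operator $Q = \E \, W^*F_zW$ satisfies $Q \leq \eta$, by Lemma \ref{lem.w}, and $Q \leq C_1F_z$. Hence
\begin{equation}\label{eq.two}
\E \, W^*F_zW \leq \eta^{1-\theta}Q^\theta \leq \eta^{1-\theta}C_1^\theta F_z^\theta \; .
\end{equation}
Functional calculus of $A_z$ also gives
\begin{equation}\label{eq.three}
F_{tz}^\theta \leq 4F_z^\theta \;\;\text{if}\;\; t \geq 1/D \; , \qquad F_{tz}^\theta \leq 2^\theta t^{-4\theta}F_z^\theta + 2F_z \;\;\text{if}\;\; t \geq 1 \; .
\end{equation}
For the second inequality, consider separately the parts of the spectrum where $|A_z| \geq 1$ and where $|A_z| < 1$.

Put $\psi_m = \sup_{|z|=1} \E\,|b_m|_z^2$, so that $\psi_0 \leq 1$. Separating the first step, we have
$$b_m = \si_k \, W_1 \, \si_{\iota^\epsilon} \, W_2 \, \si_{k'}(b) \; , \quad\text{where}\;\; W_1\xi = w_i^*\xi w_{i'} \;\;\text{and}\;\; W_2\xi = w_j\xi w_{j'}^* \; ,$$
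and where $b$ is a copy of $b_{m-1}$ that is independent of the first step. Fix a unit vector $z$. Then $z' = k^{-1}z$ is uniformly distributed on the circle. Write
$$\iota^{-\epsilon}z' = \pm(Dz_2',-z_1'/D) = tz'' \quad\text{with}\;\; |z''| = 1 \;\;\text{and}\;\; t \geq 1/D \; .$$
By \eqref{eq.one}, $|b_m|_z^2 \leq C_1^\theta\,|W_2\si_{k'}(b)|_{tz''}^2$.

If $|z_2'| \geq \eta$ and $D$ is large, then $t \geq \eta D \geq 1$ and $z'' \in \mathcal O$. By \eqref{eq.one}--\eqref{eq.three}, the average of $|W_2\si_{k'}(b)|_{tz''}^2$ over $j,j'$ is then at most
$$C_1^\theta\bigl(2^\theta(\eta D)^{-4\theta} + 2\eta^{1-\theta}\bigr)\,|b|^2_{k'^{-1}z''} \; .$$
The event $|z_2'| < \eta$ has probability at most $\eta$, and on it we have the bound $4C_1^\theta|b|^2_{k'^{-1}z''}$. Since $D^{4\theta} = 4$, we arrive at
$$\psi_m \leq C_1^{2\theta}\Bigl(\tfrac14 \, 2^\theta\eta^{-4\theta} + 2\eta^{1-\theta} + 4\eta\Bigr)\psi_{m-1} \; .$$
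As $D \to \infty$, we have $\theta \to 0$ and the coefficient tends to $\frac14 + 6\eta = 0.28$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.fixed}}

Assume that $L$ acts non-trivially on $B$, and fix $D$ as in Lemma \ref{lem.oscillate}. Write $g(\om) = a(\om)u_{l(\om)}$, so that
$$a(\om) = \si_k(w_i^*)\,\si_{k\iota^\epsilon}(w_j)\,c(l(\om)) \; .$$
We have $a(\om) = p\,a(\om) = a(\om)\al_{l(\om)}(p)$ and, by Lemma \ref{lem.w}, $\|a(\om)\|_2 \geq 0.998\,\|p\|_2$. The measure preserving involution $\om^* = (k'^{-1},j,-\epsilon,i,k^{-1})$ of $\Omega$ satisfies $g(\om^*) = g(\om)^*$.

{\bf Smoothing.} Let $\phi$ be a smooth, compactly supported probability density on $R_3 \cong \R^2$. We define $g^0(\om) = a^0(\om)u_{l(\om)}$ as follows. If $\epsilon = 1$, put $a^0(\om) = \int \phi(v)\al_v(a(\om)) \, dv$. If $\epsilon = -1$, put $g^0(\om) = g^0(\om^*)^*$. Then $a^0(\om) \in (M)_1$ and there is a constant $R_0$ such that
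\begin{equation}\label{eq.lip}
\|\al_v(a^0(\om))-a^0(\om)\| \leq R_0|v| \quad\text{for all}\;\; v \in R_3 \, , \; \om \in \Omega \; .
\end{equation}
Because $g(\om^*) = g(\om)^*$ and $g^0(\om^*) = g^0(\om)^*$, the operator
$$\cT\xi = \E \, g(\om)\,\xi\,g^0(\om)^* = \E \, a(\om)\,\al_{l(\om)}(\xi)\,a^0(\om)^*$$
is a self-adjoint contraction on $L^2(M)$. We have $\langle \cT p,p\rangle = \E\,\tau(a(\om)a^0(\om)^*)$. Taking $\phi$ concentrated near the identity, we make this larger than $0.995\,\tau(p)$. Next choose $y$ as in Lemma \ref{lem.shear}, so close to $1$ in $\|\cdot\|_2$ that $\xi = py$ is non-zero and $\langle \cT\xi,\xi\rangle \geq 0.99\,\|\xi\|_2^2$. Jensen's inequality for the spectral measure of $\cT$ gives
\begin{equation}\label{eq.jensen}
\langle \cT^m\xi,\xi\rangle \geq 0.99^m\,\|\xi\|_2^2 \quad\text{for all even}\;\; m \; .
\end{equation}

{\bf The lower bound.} Fix an even $m$ and put $l = l(\om_1)\cdots l(\om_m)$. Define $X,X_0 \in (M)_1$ by
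$$g(\om_1)\cdots g(\om_m) = Xu_l \; , \qquad g^0(\om_1)\cdots g^0(\om_m) = X_0u_l \; .$$
Define $X',X_0'$ in the same way from the $\om_j'$. Then $b_m = XX'^*$. Put $\zeta_m = X_0X_0'^*$, $Y = X_0^*\xi^*X$ and $Y' = X_0'^*\xi^*X'$.

Let $\Sigma$ be the $\sigma$-algebra generated by all the coordinates $k,\epsilon,k'$. The element $l$ is $\Sigma$-measurable, so
$$\langle \cT^m\xi,\xi\rangle = \E\,\tau(Y\al_l(\xi)) \leq \|\xi\|_2 \, \bigl(\E\,\|\E(Y \mid \Sigma)\|_2^2\bigr)^{1/2} \; .$$
Conditionally on $\Sigma$, the elements $Y$ and $Y'$ are independent and have the same law. Therefore
$$\E\,\|\E(Y \mid \Sigma)\|_2^2 = \E\,\tau(YY'^*) = \E\,\langle \xi^*b_m\xi,\zeta_m\rangle = \E\,\langle y^*b_my,\zeta_m\rangle \; .$$
Together with \eqref{eq.jensen}, this yields
\begin{equation}\label{eq.lower}
\E\,\langle y^*b_my,\zeta_m\rangle \geq 0.98^m\,\|\xi\|_2^2 \; .
\end{equation}

{\bf The upper bound.} We have
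$$X_0 = a^0(\om_1)\,\al_{l(\om_1)}(a^0(\om_2)) \cdots \al_{l(\om_1)\cdots l(\om_{m-1})}(a^0(\om_m)) \; .$$
Conjugation by $l(\om)^{\pm 1}$ expands $R_3$ by a factor of at most $D$. Summing \eqref{eq.lip} over the factors of $X_0$ and $X_0'$, we get $\|\al_v(\zeta_m)-\zeta_m\| \leq 2R_0D^m|v|$ for all $v \in R_3$.

Apply Lemma \ref{lem.shear} with $\delta = D^{-m/4} \leq 2^{-m}$ and $\rho = D^{-5m/4}$. Then $(\delta\rho)^{-\theta} = 2^{3m/4}$. Using Lemma \ref{lem.oscillate} and the concavity of the square root, we find
$$\E\,|\langle y^*b_my,\zeta_m\rangle| \leq \bigl(2\,(2^{3/4}\sqrt{0.3}\,)^m + C\,2^{-m}\bigr)^{1/2} + 2R_0\,2^{-m} \; .$$
Since $2^{3/4}\sqrt{0.3} < 0.93 < 0.97^2$, the right hand side is $O(0.97^m)$. For large $m$, this contradicts \eqref{eq.lower}. \qed

\section{Extension of $1$-cocycles}

We fix a lift $h \mapsto \hat h = c(h)u_h$ of $H$. Consider the diagonal matrices
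$$a_t = \diag(e^{(n-2)t},e^{(n-2)t},e^{-2t},\ldots,e^{-2t}) \; , \qquad a = a_1 \; .$$
They commute with $L$ and normalize $H$.

\begin{lemma}\label{lem.a}
There is an element $\hat a \in \cU(M)u_a$ that commutes with $\hat L$.
\end{lemma}
\begin{proof}
The formula $c_t(h) = \al_{a_t}(c(a_t^{-1}ha_t))$ defines a $1$-cocycle of $H$, and $c_t \to c$ uniformly on compact sets as $t \to 0$. Let $\xi_t$ be the projection of $1$ onto the $T$-invariant vectors of the representation $\pi_t(h)\xi = c(h)\al_h(\xi)c_t(h)^*$ on $L^2(M)$. By (F2) and (F3), $\xi_t \in (M)_1$ and $\|\xi_t-1\|_2 \to 0$. Theorem \ref{thm.fixed}, applied to the cocycle $\diag(c,c_t)$ in $\M_2(\mathbb C) \otimes M$, shows that $\xi_t$ is $\pi_t(H)$-invariant. Invariance under $\pi_t(L)$ means that $\xi_tu_{a_t}$ commutes with $\hat L$.

Let $P \subset M$ be the fixed point algebra of $\si(L)$. For $b \in P$, we have $\al_l(b) = c(l)^*b\,c(l)$. By Lemma \ref{lem.regular}, $(P)_1$ is equicontinuous along each of the groups $C_i$ and $R_i$. In $\SL(2,\R)$, we have
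$$\diag(\lambda,\lambda^{-1}) = x_{21}(-s'/\lambda)\,x_{12}(s)\,x_{21}(s')\,x_{12}(-s/\lambda) \quad\text{if}\;\; \lambda = 1+ss' \; .$$
So $a_t$ is a product of a bounded number of elements of $\bigcup_i (C_i \cup R_i)$ that tend to $e$ as $t \to 0$. Therefore $\sup_{b \in (P)_1}\|\al_{a_t}(b)-b\|_2 \to 0$.

Using (F3), average $b\,\xi_tu_{a_t}b^*$ over $b \in \cU(P)$. We obtain contractions $X_t \in Mu_{a_t}$ that commute with both $\hat L$ and $P$, and that satisfy $\|X_t-u_{a_t}\|_2 \to 0$. The polar part $J_t \in Mu_{a_t}$ of $X_t$ also commutes with $\hat L$ and $P$. So $z_t = J_t^*J_t$ is a central projection of $P$, and $\tau(z_t) \to 1$. As $J_t$ commutes with $z_t$, we have $J_tJ_t^* \leq z_t$. Equality follows by taking traces.

For every $m \geq 1$, the element $(J_{1/m})^m \in Mu_a$ thus commutes with $\hat L$ and $P$, and is a partial isometry whose left and right supports both equal $z_{1/m}$. Since $\bigvee_m z_{1/m} = 1$, we can choose central projections $z_m' \leq z_{1/m}$ of $P$ with sum $1$. Put $\hat a = \sum_m z_m'(J_{1/m})^m$.
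\end{proof}

Consider the abelian groups $U = \prod_{i \geq 3}C_i$ and $V = \prod_{i \geq 3}R_i$. A lift of $U$ or $V$ is called \emph{equivariant} if $\hat l\,\hat v\,\hat l^{-1} = \widehat{lvl^{-1}}$ for all $l \in L$ and all $v$. For equivariant lifts and $i \geq 3$, continuity gives
\begin{equation}\label{eq.signs}
\hx_{12}(t),\ \hx_{1i}(t),\ \hx_{i2}(t) \in \cE_+ \; , \qquad \hx_{21}(t),\ \hx_{2i}(t),\ \hx_{i1}(t) \in \cE_- \; .
\end{equation}

\begin{lemma}\label{lem.holonomy}
Each of $U$ and $V$ has a unique equivariant lift. The lift of $U$ extends the given lift of $T$.
\end{lemma}
\begin{proof}
The uniqueness and the last statement follow from \eqref{eq.signs} and Lemma \ref{lem.contract}. We construct the lift of $V$. For $U$, replace $\hat a$ by $\hat a^{-1}$.

For $v \in V$ and $m \geq 0$, put $v_m = a^mva^{-m}$. In additive notation, $v_m = e^{-nm}v$. Write $\hat a^m = u_{a^m}\xi_m$ with $\xi_m \in \cU(M)$. Since $\hat a^m$ commutes with $\hat l$, we have
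$$\al_l(\xi_m) = \al_{a^{-m}}(c(l))^*\,\xi_m\,c(l) \; .$$
For fixed $l$, the set $\{\al_{a^{-m}}(c(l))^* \mid m \geq 0\}$ is $V$-equicontinuous, because
$$\|\al_v\al_{a^{-m}}(c(l))-\al_{a^{-m}}(c(l))\|_2 = \|\al_{v_m}(c(l))-c(l)\|_2 \; .$$
Lemma \ref{lem.regular}, applied to each $R_i$, shows that $\eps(v) = \sup_m\|\al_v(\xi_m)-\xi_m\|_2$ tends to $0$ as $v \to e$ in $V$.

Define the morphisms $s_m : V \to \cE$ by $s_m(v) = \hat a^{-m}u_{v_m}\hat a^m = \xi_m^*u_v\xi_m$. Then $\|s_m(v)-u_v\|_2 \leq \eps(v)$. Since $s_{m+m'}(v) = \hat a^{-m}s_{m'}(v_m)\hat a^m$, we get
$$\|s_{m+m'}(v)-s_m(v)\|_2 = \|s_{m'}(v_m)-u_{v_m}\|_2 \leq \eps(v_m) \; .$$
So $\hat v = \lim_m s_m(v)$ exists. The map $v \mapsto \hat v$ is a morphism, and it is continuous because $\|\hat v-u_v\|_2 \leq \eps(v)$. Finally, for $v' = lvl^{-1}$,
$$\|\hat l\,s_m(v)\,\hat l^{-1}-s_m(v')\|_2 = \|c(l)u_{v'_m}c(l)^*-u_{v'_m}\|_2 \to 0 \; ,$$
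which proves equivariance.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.extension}]
Write $[x,y] = xyx^{-1}y^{-1}$. By Steinberg's theorem (see \cite[\S 6]{St} and \cite[\S 9]{Mi}), the abstract group $G$ is presented by the generators $x_{ij}(t)$, the relations
\begin{equation}\label{eq.steinberg}
x_{ij}(s)x_{ij}(t) = x_{ij}(s+t) \; , \qquad [x_{ij}(s),x_{kl}(t)] = \begin{cases} 1 & \text{if $j \neq k$, $i \neq l$,} \\ x_{il}(st) & \text{if $j = k$, $i \neq l$,}\end{cases}
\end{equation}
and the relations $h(s)h(t) = h(st)$ for $s,t \neq 0$. Here $h(t) = w(t)w(1)^{-1}$ and $w(t) = x_{12}(t)x_{21}(-1/t)x_{12}(t)$. The relations for $h$ hold in $\hat L$. The relations \eqref{eq.steinberg} that take place inside $LU$ or inside $LV$ hold for the lifts, by Lemma \ref{lem.holonomy}. We check the remaining ones. Below, $\{j,j'\} = \{1,2\}$, while $i,i'$ and $i_1,\ldots,i_4$ are at least $3$.

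By \eqref{eq.signs} and Lemma \ref{lem.contract},
\begin{equation}\label{eq.mixed}
[\hx_{ji}(s),\hx_{i'j'}(t)] = \begin{cases} \hx_{jj'}(st) & \text{if $i = i'$,} \\ 1 & \text{if $i \neq i'$.}\end{cases}
\end{equation}
If $n=3$, there are no further relations.

For $i \neq i'$, put $y_j(s,t) = [\hx_{ij}(s),\hx_{ji'}(t)]$. Conjugation by $\hx_{jj'}(r)$ fixes the second entry of this commutator. It multiplies the first entry on the right by $\hx_{ij'}(-rs)$, which commutes with the second entry by \eqref{eq.mixed}. So it fixes $y_j(s,t)$. In the same way, conjugation by $\hx_{j'j}(r)$ fixes the first entry and multiplies the second by $\hx_{j'i'}(rt)$, which commutes with the first. Hence $y_j(s,t)$ commutes with $\hat L$. Conjugating by the lifts of the diagonal matrices in $L$ and of the rotation over $\pi/2$, we deduce that $y_1(s,t) = y_2(s,t)$ and that this element depends only on $st$. We denote it by $\hx_{ii'}(st)$.

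Put $x = x_{ii'}(t)$ and $\hx = \hx_{ii'}(t)$. The matrix $x$ normalizes $U$ and commutes with $L$, while $\hx$ commutes with $\hat L$. So $u \mapsto \hx^{-1}\,\widehat{xux^{-1}}\,\hx$ is an equivariant lift of $U$. By uniqueness, $\hx\,\hat u\,\hx^{-1} = \widehat{xux^{-1}}$, and the same holds on $V$. This gives all relations between $\hx_{ii'}$ and the generators of $\hat L$, $\hat U$ and $\hat V$.

It remains to consider the relations in which all indices are at least $3$. If $i_2 \neq i_3$ and $i_1 \neq i_4$, then $\hx_{i_1i_2}(s)$ commutes with both entries of $\hx_{i_3i_4}(t) = [\hx_{i_31}(t),\hx_{1i_4}(1)]$, as required. Next, we use that $[xx',y] = [x',y]\,[x,y]$ whenever $x$ commutes with $[x',y]$. Applied to $[\hx_{i1}(s)\hx_{i1}(t),\hx_{1i'}(1)]$, this gives the additivity of $\hx_{ii'}$. For distinct $i_1,i_2,i_3$, it gives
$$\hx_{i_1i_2}(s)\,\hx_{i_2i_3}(t)\,\hx_{i_1i_2}(s)^{-1} = [\hx_{i_11}(st)\hx_{i_21}(t),\hx_{1i_3}(1)] = \hx_{i_2i_3}(t)\,\hx_{i_1i_3}(st) \; .$$
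The last two factors commute, so this is the last relation.

We have obtained a morphism $G \to \cE : g \mapsto \hat g \in \cU(M)u_g$ that extends the lift of $H$ and is continuous on each root group. By Gaussian elimination, every $g$ near $e$ is a product of a fixed number of elementary matrices whose entries depend continuously on $g$. So the morphism is continuous.

Every lift of $G$ that extends the lift of $L$ satisfies \eqref{eq.signs}. It is thus given on a generating set by the limits in Lemma \ref{lem.contract}. This proves both the uniqueness and the statement about the values of the extension.
\end{proof}

\begin{proposition}\label{prop.S}
Let $H \subset S \subset G$ be a closed subgroup and $c : S \to \cU(M)$ a $1$-cocycle. Let $\tilde c$ be the extension of $c|_H$ to $G$, and put $\tilde\si_g = \Ad\tilde c(g) \circ \al_g$. Then $\rho(s) = c(s)\tilde c(s)^*$ is fixed by $\tilde\si(G)$ for every $s \in S$.
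\end{proposition}
\begin{proof}
The map $\rho$ is a $1$-cocycle for $\tilde\si|_S$ that is trivial on $L$. So $\rho(d^msd^{-m}) = \tilde\si_{d^m}(\rho(s))$ for all $m \in \Z$. The Lie algebra of $S$ is spanned by eigenvectors of $\Ad d$. Let $Y$ be such an eigenvector and $s = \exp Y$. If the eigenvalue differs from $1$, then $d^msd^{-m} \to e$ as $m \to +\infty$ or as $m \to -\infty$, so that $\rho(s) = 1$. If it equals $1$, then $\rho(s)$ is fixed by $\tilde\si_d$, and hence by $\tilde\si(G)$, by (F1). So on the identity component $S^0$, the map $\rho$ is a morphism with $\tilde\si(G)$-fixed values.

Now let $s \in S$ be arbitrary. By (F4), $\rho$ is trivial on $s^{-1}Ls \subset S^0$. For $l \in L$, we get $\tilde\si_l(\rho(s)) = \rho(ls) = \rho(s \cdot s^{-1}ls) = \rho(s)$. We conclude by (F1).
\end{proof}

\section{Cocycle and OE superrigidity theorems}

\subsection{Proof of Theorem \ref{thm.general}}

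After applying an automorphism of $G$, we may assume that $H \subset S$. Let $\mathcal N$ be a II$_1$ factor with separable predual, $\cG \subset \cU(\mathcal N)$ a closed subgroup and $\om$ a $\cG$-valued $1$-cocycle for $\Gamma \times S \actson G$. Since $\Gamma \actson G$ has a fundamental domain, we may replace $\om$ by a cohomologous cocycle that is trivial on $\Gamma$. Then $\om|_S$ descends to $X = \Gamma \backslash G$, on which $G$ acts by $g \cdot \Gamma x = \Gamma xg^{-1}$, preserving a probability measure.

Put $M = L^\infty(X) \mathbin{\overline{\otimes}} \mathcal N$. The formula $c(s)(x) = \om(s,s^{-1} \cdot x)$ defines a $1$-cocycle with values in the closed invariant subgroup $L^0(X,\cG) \subset \cU(M)$. It is continuous because measurable morphisms $S \to \cE$ are continuous. Take $\tilde c$ and $\rho$ as in Proposition \ref{prop.S}. By Theorem \ref{thm.extension}, both take values in $L^0(X,\cG)$.

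Pulled back to the translation action $G \actson G$, the measurable cocycle $\tilde\om$ that corresponds to $\tilde c$ is a coboundary. So there is a measurable map $\varphi : G \to \cG$ such that, for all $g \in G$,
$$\tilde\om(g,\Gamma x) = \varphi(xg^{-1})\varphi(x)^{-1} \quad\text{for a.e.}\;\; x \in G \; .$$
For $\gamma \in \Gamma$, the function $x \mapsto \varphi(\gamma x)^{-1}\varphi(x)$ is invariant under right translations. So it is a.e.\ equal to a constant $\delta(\gamma)$. Since $\rho(s)$ is $\tilde\si(G)$-fixed, the function $x \mapsto \varphi(x)^{-1}\rho(s)(\Gamma x)\varphi(x)$ is likewise a.e.\ equal to a constant $\delta(s)$. From $\om(s,x) = \rho(s)(\Gamma xs^{-1})\,\tilde\om(s,\Gamma x)$, we get
$$\varphi(xs^{-1})^{-1}\om(s,x)\varphi(x) = \delta(s) \quad\text{and}\quad \varphi(\gamma x)^{-1}\om(\gamma,x)\varphi(x) = \delta(\gamma) \; .$$
Thus $\om$ is cohomologous to a cocycle that does not depend on $x$, that is, to a continuous morphism. \qed

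\subsection{Proof of Theorem \ref{thm.linear}}

We start with statement 2. Let $S_\Delta < G$ consist of the block upper triangular matrices with diagonal blocks of sizes $k$ and $n-k$ whose first block lies in $\Delta$. Let $S_k$ be the pointwise stabilizer of $e_1,\ldots,e_k$. Both groups are admissible and $S_\Delta/S_k = \Delta$. Taking the first $k$ columns identifies $G/S_k$ with a conull subset of $\M_{n,k}(\R)$.

A cocycle $\om$ for $\Gamma \times \Delta \actson G/S_k$ pulls back to $\Gamma \times S_\Delta \actson G$. By Theorem \ref{thm.general}, the pullback has the form $\varphi(g \cdot x)\delta(g)\varphi(x)^{-1}$. Since $n-k \geq 2$, the group $S_k \cong \SL(n-k,\R) \ltimes \M_{k,n-k}(\R)$ is generated by copies of $\SL(2,\R)$. By (F4), $\delta$ is trivial on $S_k$. The pullback is also trivial on $S_k$, so $\varphi$ is $S_k$-invariant. Hence $\varphi$ and $\delta$ descend, and $\om$ is cohomologous to a morphism. If $g$ acts trivially and $\om(g,\cdot) = 1$, then $\delta(g) = 1$. This gives the assertion about the quotient group.

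Statement 1 follows for $k \leq n-2$ by taking $\Delta = \{1\}$. For $k \geq n$, the action has a fundamental domain, so every cocycle is a coboundary. Let $k = n-1$ and $X = \M_{n,k}(\R)$. The stabilizer $S_k \cong \R^{n-1}$ is amenable and non-compact. So $\Gamma \actson X$ is amenable and ergodic \cite{Zi}. By \cite{CFW}, its orbit relation is hyperfinite, and it therefore has a non-trivial asymptotically invariant sequence of sets. The coboundary map
$$\partial : L^0(X,\Z/2\Z)/\{\text{constants}\} \to Z^1(\Gamma \actson X,\Z/2\Z)$$
is a continuous injective morphism of Polish groups. If the action were cocycle superrigid, the image of $\partial$ would have finite index, because $\Gamma$ is finitely generated. Being Borel, the image would be open, and $\partial$ would be a homeomorphism onto it by the open mapping theorem. The asymptotically invariant sets rule this out.

For statement 3, let $\om$ be a cocycle for the affine action with values in $\cG \subset \cU(\mathcal N)$. By statement 1, we may assume that $\om|_\Gamma$ is a morphism $\delta$. It suffices to show that $F(z) = \om(e_i,z)$ is essentially constant for each basis vector $e_i \in \Z^n$. By symmetry, take $i=1$. The group $\Gamma_1 = \Gamma \cap S_1$ is a lattice in $S_1 \cong \SL(n-1,\R) \ltimes \R^{n-1}$ and commutes with the translation by $e_1$. So $F(\gamma z) = \delta(\gamma)F(z)\delta(\gamma)^{-1}$ for all $\gamma \in \Gamma_1$.

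The function $g \mapsto F(ge_2)$ on $S_1$ is thus a vector in the representation induced from $\Ad\delta : \Gamma_1 \to \cU(L^2(\mathcal N))$. This vector is fixed by $x_{23}(\R)$. By (F1), it is fixed by $\SL(n-1,\R)$. Each $x_{1j}(t)$ is contracted by a diagonal element of $\SL(n-1,\R)$, so by Mautner's lemma the vector is fixed by $S_1$. Since $S_1e_2$ is conull in $\R^n$, the function $F$ is essentially constant. \qed

\subsection{Proof of Theorem \ref{thm.OE}}

Let $\mathbb G$ be the quotient of $\Gamma \times S$ by $\{(z,z) \mid z \in Z_0\}$. The action $\mathbb G \actson G$ is ergodic by Moore's theorem. It is $\Ufin$-cocycle superrigid by Theorem \ref{thm.general}.

We check that it is essentially free. The normalizer of the Lie algebra of $S$ is a proper Zariski closed subgroup of $G$ that contains $S$. It cannot contain a non-central conjugacy class. So for non-central $\gamma \in \Gamma$, the set $\{x \in G \mid x^{-1}\gamma x \in S\}$ lies in a proper subvariety and is negligible. This proves the essential freeness of $\mathbb G \actson G$ and of $\Gamma/Z_0 \actson G/S$.

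Following \cite{PV}, call the action of a closed subgroup $N < \mathbb G$ \emph{proper} if there is an $N$-equivariant measurable map $G \to N$. The image of $S$ in $\mathbb G$ is an open normal subgroup that acts properly, and the quotient action is $\Gamma/Z_0 \actson G/S$. Since $\mathbb G \actson G$ is essentially free, ergodic and $\Ufin$-cocycle superrigid, \cite[Lemma 5.10]{PV} applies. It says that every essentially free, ergodic action of a countable group that is SOE with this quotient is conjugate to an induction of $\mathbb G/N \actson G/N$, for some open normal subgroup $N \lhd \mathbb G$ that acts properly. Conversely, all these actions are SOE. Indeed, the actions associated with $N$ and $N'$ are both quotients of the one associated with $N \cap N'$ by normal subgroups that have a fundamental domain.

It remains to determine these subgroups, which we view inside $\Gamma \times S$. If $N \subset Z \times S$, then $N$ acts by right translation through the closed subgroup $\{zs \mid (z,s) \in N\}$ of $G$. So its image in $\mathbb G$ acts properly.

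Suppose instead that $(\gamma,s) \in N$ with $\gamma$ non-central. The commutators of $\gamma$ with elements of $\Gamma$ belong to $N \cap \Gamma$. They are not all central, since otherwise $\gamma$ would centralize a finite index subgroup of $\Gamma$, contradicting the Borel density theorem. By the normal subgroup theorem \cite{Ma}, $N \cap \Gamma$ has finite index in $\Gamma$. Being open, $N$ also contains the non-compact group $S^0$. By Moore's theorem, $N$ acts ergodically on $G$. Its orbits are contained in the negligible sets $\Gamma xS$, so the action is not proper. \qed

\end{document}
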